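# On the ordering of the eigenvalues of Cayley graphs on the symmetric group generated by transpositions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A weighted graph on $n$ vertices defines a Cayley graph on $S_n$, whose Laplacian splits over the partitions of $n$. Aldous's conjecture, now a theorem, places the least nontrivial eigenvalue in $(n-1,1)$. We prove its analogue at higher levels. For every connected weighted graph with $n$ large, and every $k\le(\log n)^{1/7}$, the least eigenvalue in $(n-k,k)$ is strictly below the spectrum of every partition whose first row is shorter than $n-k$. In this range the ferromagnetic ordering of energy levels conjectured by Nachtergaele, Spitzer and Starr therefore holds for arbitrary couplings and spins. On boxes and tori we prove that conjecture for all $k\le c_dn$.

## 1. Introduction

Let $\mathcal G$ be a connected graph on $V=\{1,\dots,n\}$ with conductances $c_{yz}=c_{zy}\ge0$, Laplacian $\Delta$ and spectral gap $\lambda$. Reading edges as transpositions, put
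$$H=\sum_{y<z}c_{yz}\bigl(1-(yz)\bigr)\in\mathbb R[S_n].$$
In the regular representation $H$ is the Laplacian of a weighted Cayley graph, and $-H$ generates the interchange process. For $\alpha\vdash n$, let $E(\alpha)$ be the least eigenvalue of $H$ in the irreducible representation $[\alpha]$. We call $n-\alpha_1$ the *level* of $\alpha$ and write $E_k=E((n-k,k))$. Thus $E_1=\lambda$.

Aldous conjectured that $E(\alpha)\ge E_1$ for all $\alpha\ne(n)$. Cesi [Ce] proved this for complete multipartite graphs, and Caputo, Liggett and Richthammer [CLR] proved it in general. It is natural to ask how the remaining representations are ordered.

On $(\mathbb C^2)^{\otimes n}$ the operator $H$ is the Hamiltonian of the Heisenberg ferromagnet, and $E_k$ is its lowest energy at total spin $n/2-k$. Nachtergaele, Spitzer and Starr [NSS1] proposed the following, known as *ferromagnetic ordering of energy levels*.

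**Ordering at level $k$ (v.1).** $E_k<E_m$ whenever $k<m\le n/2$.

The corresponding statement for the whole Cayley graph is stronger.

**Ordering at level $k$ (v.2).** $E_k<E(\alpha)$ whenever $\alpha$ has level greater than $k$.

Some restriction on $k$ is needed. For $K_{2,2}$ one has $E_1=E_2$ [Ce], and on even cycles the last two levels can be reversed [SST]. Version 1 is known at all levels for paths [NSS1, NS], and at each fixed level for sufficiently large boxes [NSS2].

Alon and Kozma [AK1] studied the inequalities $E(\alpha)\ge E(\alpha')$ that hold on all graphs. Alon [Al] showed that $E(\alpha)\ge n^{-3}E(\alpha')$ when $\alpha'$ dominates $\alpha$, and conjectured that $n^{-3}$ can be replaced by $2/3$. To our knowledge, neither version above was known on general graphs at any level $k\ge2$.

Our main result (Theorem 3.1) is that version 2 holds on **every** connected weighted graph with $n$ large, for all $k\le(\log n)^{1/7}$. It comes with the asymptotically optimal ratio between the levels. A second result (Theorem 3.3) gives version 1 up to a positive density on boxes and tori. We do not know whether a range $k\le cn$ holds on all graphs. For two partitions of the same level we obtain only an asymptotic inequality.

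Section 2 fixes notation. Section 3 states the results and recalls two rough bounds. The main proof is outlined in Section 4 and carried out in Section 5, except for one proposition, which is proved in Section 6. Section 7 treats lattices.

## 2. Representations of $S_n$ and particle configurations

Norms are Euclidean, $C$ denotes absolute constants, and "$n$ large" means larger than an absolute constant. We write $\Delta(\phi)=\langle\phi,\Delta\phi\rangle$ and $P_t=e^{-t\Delta}$, and $J$ is the projection of $\mathbb R^V$ onto the constants. For a symmetric nonnegative matrix $P$, let $H[P]=\sum_{y<z}P_{yz}(1-(yz))$.

The element $K=\sum_{y<z}(1-(yz))$ acts on $[\alpha]$ as the scalar $\binom n2-q_\alpha$, where $q_\alpha=\frac12\sum_i\alpha_i(\alpha_i-2i+1)$ (see [Ce, Section 4]). At level $m$ we have $\binom{n-m}2-\binom{m+1}2\le q_\alpha\le n(\alpha_1-1)/2$, so
$$nm/2\le K\le nm.\tag{2.1}$$

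Let $\Omega_m$ be the set of $m$-tuples $x$ of distinct vertices, viewed as positions of labelled particles. By Young's rule, $[\alpha]$ occurs in $\mathbb R^{\Omega_m}$ exactly when its level is at most $m$. A function is *harmonic* if it lies in the sum of the components of level $m$.

Let $\Sigma_a:\mathbb R^{\Omega_m}\to\mathbb R^{\Omega_{m-1}}$ be summation over $x_a$. It is equivariant, so it annihilates harmonic functions.

We identify symmetric functions with functions $g$ on $m$-subsets, and put $\Sigma g(Y)=\sum_{y\notin Y}g(Y\cup y)$. For $m\le n/2$, the kernel of $\Sigma$ is $[n-m,m]$.

**Lemma 2.1.** *If $F'$ is the non-harmonic part of $F\in\mathbb R^{\Omega_m}$, then $(n-m^2)\|F'\|^2\le\sum_a\|\Sigma_aF\|^2$. For functions on subsets, $(n-m^2)\|g'\|^2\le\|\Sigma g\|^2$.*

*Proof.* In $K$, separate the moves to empty sites from the exchanges of two particles. The exchanges form a nonnegative operator, so $\sum_a\Sigma_a^*\Sigma_a\ge m(n-m+1)-K$. By (2.1), this is at least $n-m^2$ on levels below $m$. Finally, $\sum_a\Sigma_a^*\Sigma_a$ is nonnegative and equivariant. ∎

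**Lemma 2.2.** *Split the labels into groups, and extend $F$ by zero to configurations in which different groups may overlap. Let $H_B$ denote $H$ acting on the coordinates of the group $B$. Then*
$$\langle F,HF\rangle\ge\sum_B\langle F,H_BF\rangle-\sum_xF(x)^2\sum_{a,b}c_{x_ax_b},$$
*where $(a,b)$ runs over ordered pairs of labels in different groups.*

*Proof.* The two operators differ only on edges occupied by particles of different groups. There $H$ has a nonnegative exchange term, while $\sum_BH_B$ has the diagonal term which is being subtracted. ∎

The *density* of $F$ is $\rho_y=\sum_{x\ni y}F(x)^2$. It satisfies
$$\Delta(\sqrt\rho)\le\langle F,HF\rangle.\tag{2.2}$$
Indeed, let $s$ be the mass of $F^2$ on $\{y\in x,z\notin x\}$, and $s'$ its mass on $\{z\in x,y\notin x\}$. Then
$$\langle F,(1-(yz))F\rangle\ge(\sqrt s-\sqrt{s'})^2\ge(\sqrt{\r.y}-\sqrt{\rho_z})^2,$$
where the last expression is $(\sqrt{\rho_y}-\sqrt{\rho_z})^2$.

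Besides Aldous's theorem, we use three published results.

* **Octopus inequality** [CLR, Theorem 2.3]. For $v\in V$ and numbers $a_y\ge0$, $y\ne v$,
$$\Bigl(\sum_ya_y\Bigr)\sum_ya_y(1-(vy))\ge\sum_{y<z}a_ya_z(1-(yz)).$$
* **Negative correlation** [Li, Proposition VIII.1.7]. For the symmetric exclusion process $\eta_t$ started from a fixed set, $\mathbb P(Y\subset\eta_t)\le\prod_{y\in Y}\mathbb P(y\in\eta_t)$.
* **Stability** [BBL]. A polynomial is *stable* if it has no zero with all variables in the open upper half-plane. If $f$ is real, multi-affine and stable, then so is $(1-p)f+p\,(yz)f$ for $0\le p\le1$.

## 3. Eigenvalues of Cayley graphs and levels

Throughout, $\delta=(\log n)^{-1/3}$.

**Theorem 3.1.** *There are absolute constants $C$ and $n_0$ such that the following hold for every connected weighted graph with $n\ge n_0$ vertices.*

*(a) If $\alpha$ has level $m$ and $1\le k\le m\le(\log n)^{1/3}$, then*
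$$\frac{E(\alpha)}m\ge(1-C\delta)\,\frac{E_k}k .$$

*(b) If $1\le k\le(\log n)^{1/7}$ and $\alpha$ has any level greater than $k$, then*
$$E(\alpha)\ge\Bigl(1+\frac1{2k}\Bigr)E_k .$$

On the complete graph $E(\alpha)=nm-O(m^2)$. In the range of (a), the infimum of $E(\alpha)/E_k$ over all graphs is therefore $(1+o(1))\,m/k$. This answers asymptotically, for these pairs, the question in [Al] about optimal comparison constants.

**Corollary 3.2.** *Consider a Heisenberg ferromagnet with arbitrary spins $s_v$ and arbitrary connected couplings, and let $n=\sum_v2s_v\ge n_0$. For $1\le k\le(\log n)^{1/7}$, the lowest energy at total spin $n/2-k$ is strictly below every energy at smaller total spin.*

*Proof.* Replace each spin by $2s_v$ vertices joined by conductances $T$, and let $T\to\infty$. The numbers $E_k$ converge to the energies in question, which are positive. The inequality in (b) does not depend on $T$. ∎

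For the second result, let $\Phi$ be an orthonormal basis of the eigenfunctions of $\Delta$ with eigenvalue in $(0,2500\lambda]$, and define
$$\beta=n\max_y\sum_{\phi\in\Phi}\Bigl[\phi_y^2+\frac1\lambda\sum_zc_{yz}(\phi_y-\phi_z)^2\Bigr]\ge1 .$$

**Theorem 3.3.** *If $1\le k\le10^{-7}n/\beta$, then $E_m\ge E_k+\lambda/2$ for all $k<m\le n/2$.*

On a vertex-transitive graph the sum defining $\beta$ does not depend on $y$, so $\beta\le5001\,|\Phi|$. On the box $\{1,\dots,N\}^d$ and the torus $\mathbb Z_N^d$, the functions in $\Phi$ are products of sines and cosines of boundedly many oscillations, so $\beta\le C_d$. On these graphs, version 1 thus holds for all $k\le c_dn$.

The next two lemmas are known, and we include their short proofs. The doubling argument is due to Alon and Kozma [AK2], and its heat kernel form to Hermon, Kozma and Salez [HKS]. The first bound in Lemma 3.5 is Alon's [Al].

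**Lemma 3.4.** *For every $t>0$, $H\ge t^{-1}H[P_t]$.*

*Proof.* Let $P$ be symmetric and stochastic. The octopus inequality at $v$ gives
$$\sum_{y<z}P_{vy}P_{vz}(1-(yz))\le\sum_{y\ne v}P_{vy}(1-(vy)).$$
Here the pairs containing $v$ contribute the fraction $P_{vv}$ of the right side, and the other pairs at most the fraction $1-P_{vv}$. Summing over $v$ gives $H[P^2]\le2H[P]$. Hence $H[P_t]\le2^rH[P_{t/2^r}]$, and the right side tends to $tH$ as $r\to\infty$. ∎

Combine this with Lemma 2.2, taking singleton groups. For a unit vector $F$,
$$t\langle F,HF\rangle\ge\sum_a\langle F,(I-P_t)_aF\rangle-\max_{x\in\Omega_m}\langle1_x,P_t1_x\rangle.\tag{3.1}$$
The subscript $a$ indicates the coordinate acted on, and $1_x$ is the indicator of the occupied set.

**Lemma 3.5.** *Let $\alpha$ have level $m$. If $m\le n/2$, then $E(\alpha)\ge m\lambda/9$. For all $m$, $E(\alpha)\ge m\lambda/(4\log2n)$.*

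*Proof.* For harmonic $F$, the right side of (3.1) is at least $m(1-2e^{-\lambda t}-m/n)$. Take $\lambda t=\log8$ to get the first bound. When $\lambda t=\log2n$, all entries of $P_t$ are at least $1/(2n)$, and the second bound follows from Lemma 3.4 and (2.1). ∎

## 4. Outline of the proof

Comparing each level with $\lambda$ cannot prove Theorem 3.1, because $E_k$ need not be comparable to $k\lambda$. If one vertex is attached very weakly, $\lambda$ is tiny, but only one particle can use that vertex.

We therefore separate two kinds of particles in an eigenfunction of level $m$.

1. Some particles are confined to a small set $U$. If there are $j$ of them, they pay at least the Dirichlet energy $D_j$ of $j$ particles in $U$. They may interact strongly, but stability shows that $D_j/j$ is nondecreasing.
2. The others are spread out. Each pays asymptotically at least $\mu$, the least energy of a spread-out one-particle state. The point here is that forming bound clusters does not lower the energy.

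Up to small errors, this gives $E(\alpha)\ge D_j+(m-j)\mu$ for some $j$. Conversely, a product trial function gives $E_k\le D_i+(k-i)\mu$ for every $i\le k$. A suitable choice of $i$ proves (a).

The scheme is modelled on the HVZ theorem and IMS localization for many-body Schrödinger operators [CFKS]. A general graph supplies no useful distance, so we build the cutoffs from the eigenfunction itself and from the heat kernel.

## 5. Proof of Theorem 3.1

### 5.1. Four ingredients

The first ingredient is proved in Section 6.

**Proposition 5.1.** *For $n$ large and $\alpha$ of level $m\le1/\delta$, $E(\alpha)\ge(1-C\delta)m\lambda$.*

For $U\subset V$ and $j\le|U|$, let $D_j=D_j(U)$ be the minimum of $\langle F,HF\rangle$ over unit vectors $F\in\mathbb R^{\Omega_j}$ supported on $U^j$, with $D_0=0$. The minimum is attained by a symmetric function, since replacing $F$ by its root mean square over orderings does not increase the energy.

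**Proposition 5.2.** *If $1\le i\le j\le|U|$, then $D_i/i\le D_j/j$.*

*Proof.* Let each edge exchange the contents of its endpoints at rate $c_{yz}$, and delete a particle when it leaves $U$. Let $p_j(t)$ be the largest probability, over initial positions, that $j$ given particles all survive until time $t$. It is the largest row sum of the Dirichlet semigroup, so $-t^{-1}\log p_j(t)\to D_j$.

Start from a maximizing position. The generating polynomial of the set of survivors, in variables $\zeta_y$, is initially a monomial. The dynamics of a single edge inside $U$ preserves stability by [BBL]. Deletion at $y$ acts by $\zeta_y\mapsto p\zeta_y+1-p$, which also preserves it. By the Trotter formula and Hurwitz's theorem, the polynomial is stable at time $t$.

The number $N$ of survivors thus has a real-rooted generating function. It is therefore a sum of $j$ independent Bernoulli variables, with parameters $\pi_1,\dots,\pi_j$. By the arithmetic–geometric mean inequality,
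$$\binom ji p_i(t)\ge\mathbb E\binom Ni=\sum_{|I|=i}\prod_{a\in I}\pi_a\ge\binom ji(\pi_1\cdots\pi_j)^{i/j}=\binom jip_j(t)^{i/j}.$$
Let $t\to\infty$. ∎

Next we define the energy of a spread-out particle. For $1/n<\theta\le1$, let
$$\mu=\min\{\operatorname{tr}(\Delta M):\ M\succeq0,\ M\mathbf 1=0,\ \operatorname{tr}M=1,\ M_{yy}\le\theta\ \text{for all }y\}.$$

**Lemma 5.3.** *(i) There is a random unit vector $\phi\perp\mathbf 1$ with $\mathbb E\Delta(\phi)=\mu$, $\mathbb E\phi_y^2\le\theta$ for all $y$, and $\mathbb E\|\phi\|_4^4\le3\theta$.*

*(ii) For $0<\nu\le\mu$ there is $W:V\to[0,\infty)$ with $\sum_yW_y\le\nu/\theta$ such that the graph with conductances $c_{yz}+(W_y+W_z)/n$ has gap at least $\nu$.*

*Proof.* (i) Diagonalize a minimizer as $M=\sum_r\sigma_re_re_r^T$, and take $\phi=\sum_r\pm\sqrt{\sigma_r}\,e_r$ with independent signs. Then $\mathbb E\phi\phi^T=M$ and $\mathbb E\phi_y^4\le3M_{yy}^2$.

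(ii) The matrix $(I-J)/(n-1)$ satisfies the diagonal constraints strictly. By Lagrange duality there is $W'\ge0$ such that, on $\mathbf 1^\perp$,
$$\Delta+W'\ge\mu':=\mu+\theta\sum_yW'_y .$$
Put $W=\nu W'/\mu'$. Then $\Delta+W\ge\nu$ on $\mathbf 1^\perp$ and $\sum W_y\le\nu/\theta$. For $\phi\perp\mathbf 1$, the added edges contribute $\frac1n\sum_{y,z}W_y(\phi_y-\phi_z)^2\ge\sum_yW_y\phi_y^2$. ∎

Write $H+H_W$ for the operator of the enlarged graph. Since $\langle F,(1-(yz))F\rangle\le2(\rho_y+\rho_z)$, we have
$$H_W\le\frac{2\nu}\theta,\qquad\langle F,H_WF\rangle\le\frac2n\sum_{y,z}W_y(\rho_y+\rho_z).\tag{5.1}$$

**Lemma 5.4.** *Let $n$ be large, $k\le\log n$, and $0\le i\le\min(k,|U|)$. Let $\varphi$ be a unit vector vanishing on $U$. Suppose that $\kappa:=k^2\|\varphi\|_4^4\le1/2$ and $|U|+(\sum_y\varphi_y)^2+k\le n^{2/3}$. Then*
$$E_k\le(1+n^{-1/4})\Bigl(D_i+\frac{(k-i)\Delta(\varphi)}{1-\kappa}\Bigr).$$
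*When $i=k$, no $\varphi$ is needed.*

*Proof.* Let $j=k-i$, and let $u$ be a unit minimizer for $D_i$, viewed as a function on $i$-subsets of $U$. For a $k$-subset $T$, put
$$g(T)=u(T\cap U)\prod_{y\in T\setminus U}\varphi_y\quad\text{if }|T\cap U|=i,$$
and $g(T)=0$ otherwise.

Let $e_r$ be the $r$-th elementary symmetric function of the numbers $\varphi_y^2$, with $e_{-1}=0$. Then $\|g\|^2=e_j$. Since $r!\,e_r\le1$ and $j!\,e_j\ge1-\kappa$, we have $e_{j-1}\le je_j/(1-\kappa)$.

Edges inside $U$ act only on $u$, and edges outside $U$ act only on the product. An edge between $U$ and its complement changes $|T\cap U|$, so it contributes at most the boundary terms of $u$ and of $\varphi$. Hence
$$\langle g,Hg\rangle\le D_ie_j+\Delta(\varphi)e_{j-1}.$$

To estimate $\Sigma g(Y)$, consider separately $|Y\cap U|=i-1$ and $|Y\cap U|=i$. Cauchy–Schwarz gives
$$\|\Sigma g\|^2\le k|U|\,e_j+\Bigl(\bigl|\textstyle\sum_y\varphi_y\bigr|+\sqrt k\Bigr)^2e_{j-1}\le4kn^{2/3}\|g\|^2 .$$
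By Lemma 2.1, all but a fraction $8kn^{-1/3}$ of $\|g\|^2$ lies in $[n-k,k]$. The other components have nonnegative energy, and the claim follows. ∎

### 5.2. Proof of part (a)

Let $F\in\mathbb R^{\Omega_m}$ be a harmonic unit eigenvector with eigenvalue $E=E(\alpha)>0$. Its density $\rho$ has total mass $m$. Set $L=1/\delta$, so that $m\le L$ and $\log n=L^3$.

*Step 1: finding a gap in the density.* There are at least $L^2/10$ disjoint intervals of length $4L$ with centres in $[-\frac12\log n,-L]$. So we can choose $\theta\in[n^{-1/2},e^{-L}]$ such that the sites with $|\log(\rho_y/\theta)|<2L$ carry $\rho$-mass at most $10\delta$. Put
$$U=\{\rho>\theta e^L\},\qquad U'=\{\rho<\theta e^{-L}\}.$$

Let $\eta_y$ equal $0$ if $|\log(\rho_y/\theta)|\le L$, equal $1$ if $|\log(\rho_y/\theta)|\ge2L$, and be linear in $\log\rho_y$ in between. Let $\chi(x)=\prod_a\eta_{x_a}$ and $\tilde F=\chi F$. Then $\|\tilde F\|^2\ge1-10\delta$.

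With $r(x,x')$ the jump rates of $-H$, the eigenvalue equation gives
$$\langle\tilde F,H\tilde F\rangle=E\|\tilde F\|^2+\frac12\sum_{x,x'}r(x,x')(\chi(x)-\chi(x'))^2F(x)F(x').$$
Exchanging two particles does not change $\chi$. The last term is therefore at most $\sum_{y<z}c_{yz}(\eta_y-\eta_z)^2\sqrt{\rho_y\rho_z}$. Using $\sqrt{ab}\,(\log a-\log b)^2\le4(\sqrt a-\sqrt b)^2$ and (2.2), we obtain
$$\langle\tilde F,H\tilde F\rangle\le(1+4L^{-2})E.\tag{5.2}$$

*Step 2: separating the two groups.* Write $\tilde F=\sum_AF_A$, where $F_A$ is supported on the configurations in which the particles with labels in $A$ are in $U$ and the others are in $U'$. Compare $\sum_A\langle F_A,(H_A+H_{A^c})F_A\rangle$ with $\langle\tilde F,H\tilde F\rangle$, edge by edge.

The two agree except on edges with $y\in U$ and $z\in U'$. On such an edge the difference is $c_{yz}$ times the sum of two terms:

* the mass of $\tilde F^2$ where both endpoints are occupied;
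* the part of $\langle\tilde F,(yz)\tilde F\rangle$ where at least one endpoint is occupied.

This sum is at most $4\sqrt{\rho_y\rho_z}$. Since $\rho_y\ge e^{2L}\rho_z$, it is at most $8e^{-L}(\sqrt{\rho_y}-\sqrt{\rho_z})^2$. By (2.2) and (5.2),
$$\sum_A\langle F_A,(H_A+H_{A^c})F_A\rangle\le(1+\delta)E.\tag{5.3}$$

*Step 3: the lower bound.* By definition, $\langle F_A,H_AF_A\rangle\ge D_{|A|}\|F_A\|^2$. For the other group, take the number $\mu$ associated with our $\theta$, let $\nu=\min(\mu,2E)$, and take $W$ from Lemma 5.3(ii).

Let $F'_A$ be the part of $F_A$ which is non-harmonic in the coordinates $A^c$. Because $\Sigma_aF=0$, summing $\eta_{x_a}1_{U'}(x_a)F$ over $x_a$ is the same as summing $(\eta_{x_a}1_{U'}(x_a)-1)F$. The latter factor is supported on $\{\rho>\theta e^{-2L}\}$, which has at most $me^{2L}\sqrt n$ sites. Cauchy–Schwarz and Lemma 2.1 give
$$\sum_A\|F_A'\|^2\le\frac2n\sum_A\sum_{a\notin A}\|\Sigma_aF_A\|^2\le\frac{2m^2e^{2L}}{\sqrt n}\le n^{-1/3}.$$

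The total density of the particles in the groups $A^c$ is at most $\theta e^{-L}$ at every site. By (5.1), $H_W$ contributes at most $4\nu e^{-L}$ on these groups. Now apply Proposition 5.1 to the enlarged graph, with the coordinates in $A$ fixed. This yields
$$\sum_A\langle F_A,H_{A^c}F_A\rangle\ge(1-C\delta)\nu\sum_A(m-|A|)\|F_A\|^2-\nu\bigl(mn^{-1/3}+4e^{-L}\bigr).$$
Since $\nu\le2E$, comparison with (5.3) shows that for some $j\le\min(m,|U|)$,
$$D_j+(m-j)\nu\le(1+C\delta)E.\tag{5.4}$$

If $j=m$, then $D_k\le kD_m/m$ by Proposition 5.2. Lemma 5.4 with $i=k$ then finishes the proof, since $|U|\le m\sqrt n$.

Assume from now on that $j<m$. Then (5.4) forces $\nu=\mu<2E$. Choose $i=0$ if $D_j\ge j\mu$, and $i=\min(j,k)$ otherwise. In the second case $D_i/i\le D_j/j<\mu$ and $i/k\ge j/m$. In both cases,
$$D_i+(k-i)\mu\le\frac km\bigl(D_j+(m-j)\mu\bigr)\le(1+C\delta)\frac kmE.\tag{5.5}$$

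*Step 4: the trial function.* Let $\xi=\min\bigl(1,\sqrt{\rho/(\theta e^L)}\bigr)$. It equals $1$ on $U$, and
$$\|\xi\|^2\le\frac m{\theta e^L},\qquad\Delta(\xi)\le\frac E{\theta e^L}.$$
For the random vector $\phi$ of Lemma 5.3(i), put
$$X=\sum_{y<z}c_{yz}\phi_z^2(\xi_y-\xi_z)^2,\qquad Z=\|\xi\phi\|^2+X/E+\|\phi\|_4^4 .$$
Then $\mathbb EZ\le5me^{-L}$. Fix a realization with $\Delta(\phi)/\mu+e^{L/2}Z\le1+5me^{-L/2}$. In particular $Z\le2e^{-L/2}$.

The function $\phi'=(1-\xi)\phi$ vanishes on $U$. For $n$ large it satisfies
$$\|\phi'\|^2\ge1-e^{-L/5},\qquad\Delta(\phi')\le\bigl(\sqrt{\Delta(\phi)}+\sqrt X\bigr)^2\le\mu+e^{-L/5}E .$$
Also $\|\phi'\|_4^4\le2e^{-L/2}$, and $(\sum_y\phi'_y)^2=(\sum_y\xi_y\phi_y)^2\le m\sqrt n$.

Lemma 5.4 therefore applies to $\varphi=\phi'/\|\phi'\|$. Together with (5.5), it gives
$$E_k\le(1+C\delta)\frac kmE+Cke^{-L/5}E .$$
Since $me^{-L/5}\le\delta$ for $n$ large, this proves (a). ∎

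### 5.3. Proof of part (b)

Let $\alpha$ have level $m>k$. If $m\le1/\delta$, the claim follows from (a), because $k\delta\to0$.

Suppose that $m>1/\delta$, and take $\theta=1/(24k^2)$ in Lemma 5.3. Some realization of $\phi$ has $\Delta(\phi)\le2\mu$ and $\|\phi\|_4^4\le6\theta$. Lemma 5.4 with $U=\emptyset$ then gives $E_k\le3k\mu$.

Now take $\nu=\mu$ in Lemma 5.3(ii) and apply Lemma 3.5 to the enlarged graph. By (5.1),
$$E(\alpha)\ge\Bigl(\frac{(\log n)^{1/3}}9-48k^2\Bigr)\mu .$$
Since $k^2\le(\log n)^{2/7}$, the right side exceeds $6k\mu\ge2E_k$ for $n$ large. ∎

## 6. The energy of $m$ particles

We prove Proposition 5.1. Let $P=P_{\delta/\lambda}$, $h=H[P]$ and $\gamma=1-e^{-\delta}$. Then $I-P\ge\gamma(I-J)$. By Lemma 3.4, it suffices to prove
$$\langle F,hF\rangle\ge(1-C\delta)m\gamma\tag{6.1}$$
for harmonic unit vectors $F\in\mathbb R^{\Omega_m}$.

*A partition of unity.* Let $R=\sum_{r\ge0}2^{-r-1}P^r$. This matrix is symmetric and stochastic, with positive entries, and entrywise $P\le4R$ and $PR\le2R$. In this section, put $L=(\log n)^{1/2}$ and $D=e^{2L}$.

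Let $\omega(y,z)$ equal $0$ if $R_{yz}\le e^{-2L}$, equal $\pi/2$ if $R_{yz}\ge e^{-L}$, and be linear in $\log R_{yz}$ in between. Call $y$ and $z$ *near* if $R_{yz}>e^{-2L}$. Each site is near at most $D$ sites. For a graph $\Gamma$ on the $m$ labels, define
$$\chi_\Gamma(x)=\prod_{ab\in\Gamma}\sin\omega(x_a,x_b)\prod_{ab\notin\Gamma}\cos\omega(x_a,x_b),\qquad F_\Gamma=\chi_\Gamma F .$$
Then $\sum_\Gamma\chi_\Gamma^2=1$. With $r(x,x')$ the jump rates of $-h$,
$$\sum_\Gamma\langle F_\Gamma,hF_\Gamma\rangle-\langle F,hF\rangle=\sum_{x,x'}r(x,x')\Bigl(1-\prod_{a<b}\cos\bigl(\omega(x_a,x_b)-\omega(x'_a,x'_b)\bigr)\Bigr)F(x)F(x').$$

The bracket is at most $CL^{-2}\sum_{a<b}(\log s_{ab})^2$, where $s_{ab}=R_{x'_ax'_b}/R_{x_ax_b}$. For each pair $a<b$, use
$$2|F(x)F(x')|\le s_{ab}^{1/2}F(x)^2+s_{ab}^{-1/2}F(x')^2\qquad\text{and}\qquad s^{1/2}(\log s)^2\le3(1+s).$$
We have $s_{ab}=1$ unless exactly one of the two particles moves. Since $PR\le2R$, it follows that $\sum_{x'}r(x,x')s_{ab}^{1/2}(\log s_{ab})^2\le18$. Therefore
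$$\sum_\Gamma\langle F_\Gamma,hF_\Gamma\rangle\le\langle F,hF\rangle+Cm^2/\log n.\tag{6.2}$$

Fix $\Gamma$, and let $B$ be the set of its non-isolated vertices. Apply Lemma 2.2 with the group $B$ and a singleton for each isolated vertex. On the support of $F_\Gamma$, non-adjacent labels satisfy $P_{x_ax_b}\le4e^{-L}$. Thus
$$\langle F_\Gamma,hF_\Gamma\rangle\ge\langle F_\Gamma,h_BF_\Gamma\rangle+\sum_{a\notin B}\langle F_\Gamma,(I-P)_aF_\Gamma\rangle-4m^2e^{-L}\|F_\Gamma\|^2.\tag{6.3}$$

*Isolated particles.* Each term of the middle sum is at least $\gamma(\|F_\Gamma\|^2-n^{-1}\|\Sigma_aF_\Gamma\|^2)$. Fix all coordinates except $x_a$. The unit vector $(\chi_\Gamma(x))_\Gamma$ is then constant as $x_a$ ranges outside a set of at most $mD$ sites. Subtracting this constant and using $\Sigma_aF=0$, we get
$$\sum_\Gamma\|\Sigma_aF_\Gamma\|^2\le4mD.\tag{6.4}$$

*Clustered particles.* Suppose $B\ne\emptyset$, and fix the coordinates outside $B$. Then $F_\Gamma$ is supported on the set $\mathcal C$ of configurations of $B$ in which adjacent labels are near each other.

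Let $G$ be a unit vector supported on $\mathcal C$, and let $X_t$ be the process generated by $-h_B$. Jensen's inequality and the row sum bound give
$$e^{-t\langle G,h_BG\rangle}\le\|1_{\mathcal C}e^{-th_B}1_{\mathcal C}\|\le\max_x\mathbb P_x(X_t\in\mathcal C).$$

Take $t=(\log n)/(2\gamma)$, and let $\Theta=e^{-t(I-P)}1_x$ be the density at time $t$. Then
$$\|\Theta\|^2\le m^2/n+me^{-2\gamma t}\le2m^2/n .$$
By negative correlation, $\mathbb P_x(X_t=x')\le\prod_{a\in B}\Theta(x'_a)$.

Choose a spanning tree in each component of $\Gamma$ on $B$. Each tree has $v\ge2$ vertices. Once one of its particles is placed, the others can be placed in at most $D^{v-1}$ ways. By the arithmetic–geometric mean inequality, the sum of $\prod_a\Theta(x'_a)$ over the placements of this tree is at most
$$D^{v-1}\sum_y\Theta(y)^v\le(D\|\Theta\|)^v .$$
Multiplying over the trees gives $\mathbb P_x(X_t\in\mathcal C)\le(2mD/\sqrt n)^{|B|}$. Taking logarithms,
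$$\langle F_\Gamma,h_BF_\Gamma\rangle\ge(1-C/L)\,|B|\,\gamma\,\|F_\Gamma\|^2.\tag{6.5}$$

Sum (6.3) over $\Gamma$, and use (6.2), (6.4) and (6.5):
$$\langle F,hF\rangle\ge(1-C/L)m\gamma-Cm^2\Bigl(\frac1{\log n}+e^{-L}+\frac Dn\Bigr).$$
Since $m\le1/\delta$, $\gamma\ge\delta/2$ and $\log n=\delta^{-3}$, this is (6.1). Proposition 5.1, and with it Theorem 3.1, is proved. ∎

## 7. Ordering at positive density

We prove Theorem 3.3, working with functions on subsets.

*An upper bound.* We first claim that for $1\le k\le n/(10\beta)$,
$$\min_{k\le m\le n/2}E_m\le150k\lambda.\tag{7.1}$$
Let $\phi\in\Phi$ have eigenvalue $\lambda$, and put $\vartheta=\sqrt{5k}\,\phi$. Then $|\vartheta_y|\le\pi/4$. On all subsets of $V$, define the unit vector
$$f(T)=\prod_{y\in T}\sin\vartheta_y\prod_{y\notin T}\cos\vartheta_y .$$
It satisfies $\langle f,(1-(yz))f\rangle=\sin^2(\vartheta_y-\vartheta_z)$. Hence $\langle f,Hf\rangle\le5k\lambda$ and $\langle f,Kf\rangle\ge2kn$.

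Let $\ell$ be a random level, distributed according to the squared norms of the isotypic components of $f$. By (2.1), $\mathbb E\ell\ge2k$. The level is at most $|T|$, which under $f^2$ is a sum of independent Bernoulli variables with mean at most $5k$. So $\mathbb E\ell^2\le30k^2$. By Cauchy–Schwarz, $\mathbb P(\ell\ge k)\ge1/30$, which proves (7.1).

Now let $k\le10^{-7}n/\beta$, and let $m$ minimize $E_m$ over $k<m\le n/2$. Write $E=E_m$. By Aldous's theorem, (7.1) and Lemma 3.5,
$$\lambda\le E\le150m\lambda,\qquad m\le2700k,\qquad\beta m/n\le1/2400 .$$
It suffices to show that $E_{m-1}\le E-\lambda/2$, since minimality then forces $m=k+1$.

*Occupation of the low modes.* Let $g\in\ker\Sigma$ be a unit eigenvector on $m$-subsets, with eigenvalue $E$ and density $\rho$. Define $\psi_yg(Y)=g(Y\cup y)$ for $y\notin Y$, and $\psi_yg(Y)=0$ otherwise. Put
$$\psi(\phi)=\sum_y\phi_y\psi_y,\qquad u_\phi=\psi(\phi)g,\qquad N=\sum_{\phi\in\Phi}\|u_\phi\|^2 .$$
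The operators $\psi(\phi)$ commute with $\Sigma=\psi(\mathbf 1)$, so each $u_\phi$ lies in $[n-m+1,m-1]$.

Take $t=1/(1200\lambda)$, and let $\Pi$ be the projection onto the span of $\Phi$. Then $P_t\le J+\Pi+\frac18I$, and
$$\langle1_x,P_t1_x\rangle\le(1+\beta)m^2/n+m/8\le m/4 .$$
Inequality (3.1) gives $m/8\ge tE\ge m-N-m/8-m/4$. Thus $N\ge m/2$.

*Removing one particle.* From $(yz)\psi(\phi)=\bigl[\psi(\phi)-(\phi_y-\phi_z)(\psi_y-\psi_z)\bigr](yz)$ we get
$$(H-E)u_\phi=-\psi(\Delta\phi)g+\sum_{y<z}c_{yz}(\phi_y-\phi_z)\,w_{yz},\qquad w_{yz}=(\psi_y-\psi_z)(1+(yz))g .$$
The vector $w_{yz}$ is antisymmetric under $(yz)$. It involves only the sets containing both $y$ and $z$, and
$$\|w_{yz}\|^2=8\sum_{T\ni y,z}g(T)^2\le4(\rho_y+\rho_z).$$
Consequently, for every $u$,
$$|\langle u,w_{yz}\rangle|=\tfrac12\bigl|\langle(1-(yz))u,w_{yz}\rangle\bigr|\le\sqrt{2(\rho_y+\rho_z)\,\langle u,(1-(yz))u\rangle}.$$

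Let $E'=N^{-1}\sum_\phi\langle u_\phi,Hu_\phi\rangle$, so that $E_{m-1}\le E'$. By the definition of $\beta$,
$$\sum_\phi\sum_{y<z}c_{yz}(\phi_y-\phi_z)^2(\rho_y+\rho_z)\le\frac{\beta\lambda m}n\le\frac{2\beta\lambda N}n .$$
Pair the identity for $(H-E)u_\phi$ with $u_\phi$, sum over $\Phi$, and apply Cauchy–Schwarz:
$$E'\le E-\lambda+2\sqrt{\frac{E'\beta\lambda}n}\le E-\lambda+\frac{\lambda E'}{4E}+\frac{4\beta E}n\le E-\frac{3\lambda}4+\frac{\lambda E'}{4E}.$$
Hence $E'\le E\,\dfrac{E-3\lambda/4}{E-\lambda/4}\le E-\lambda/2$, and Theorem 3.3 is proved. ∎

## References

[Al] G. Alon, *Spectral comparison on Specht modules and mixing of the interchange process*, arXiv:2610.22151.

[AK1] G. Alon and G. Kozma, *Ordering the representations of $S_n$ using the interchange process*, Canad. Math. Bull. 56 (2013).

[AK2] G. Alon and G. Kozma, *Comparing with octopi*, Ann. Inst. Henri Poincaré Probab. Stat. 56 (2020), 2672–2685.

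[BBL] J. Borcea, P. Brändén and T. M. Liggett, *Negative dependence and the geometry of polynomials*, J. Amer. Math. Soc. 22 (2009), 521–567.

[CLR] P. Caputo, T. M. Liggett and T. Richthammer, *Proof of Aldous' spectral gap conjecture*, J. Amer. Math. Soc. 23 (2010), 831–851.

[Ce] F. Cesi, *On the eigenvalues of Cayley graphs on the symmetric group generated by a complete multipartite set of transpositions*, J. Algebraic Combin. 32 (2010).

[CFKS] H. Cycon, R. Froese, W. Kirsch and B. Simon, *Schrödinger Operators*, Springer, 1987.

[HKS] J. Hermon, G. Kozma and J. Salez, *Universality of cutoff for the exclusion process*, arXiv:2609.31187.

[Li] T. M. Liggett, *Interacting Particle Systems*, Springer, 1985.

[NS] B. Nachtergaele and S. Starr, *Ferromagnetic Lieb–Mattis theorem*, Phys. Rev. Lett. 94 (2005), 057206.

[NSS1] B. Nachtergaele, W. Spitzer and S. Starr, *Ferromagnetic ordering of energy levels*, J. Stat. Phys. 116 (2004), 719–738.

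[NSS2] B. Nachtergaele, W. Spitzer and S. Starr, *Asymptotic ferromagnetic ordering of energy levels for the Heisenberg model on boxes*, preprint, 2015.

[SST] W. Spitzer, S. Starr and L. Tran, *Counterexamples to ferromagnetic ordering of energy levels*, J. Math. Phys. 53 (2012).
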